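\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cosupp}{cosupp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Thick}{Thick}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\StMod}{\mathsf{StMod}}
\DeclareMathOperator{\stmod}{\mathsf{stmod}}
\DeclareMathOperator{\Stab}{\mathsf{Stab}}
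\newcommand{\kos}[2]{{#1}/\!\!/{#2}}
\newcommand{\gam}{\varGamma}
\newcommand{\lam}{\varLambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\T}{\mathsf T}
\newcommand{\U}{\mathsf U}
\newcommand{\D}{\mathsf D}
\newcommand{\C}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\sO}{\mathsf O}
\newcommand{\V}{\mathcal V}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\title{Stratification, costratification and the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every self-injective algebra with finitely generated cohomology, we classify the localizing and the colocalizing subcategories of the stable module category that are closed under central bimodules. The classification holds in any smooth dg category with noetherian cohomology. We deduce that, for braided finite tensor categories with finitely generated cohomology, stratification, costratification and the classification of thick ideals of finite length objects are equivalent problems. As an application we classify all localizing and colocalizing subcategories for Hopf algebras with a central series, without assuming cocommutativity.
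\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be a finite dimensional self-injective algebra over a field $k$, with $A/\rad A$ separable, and let $\StMod A$ be the stable category of all $A$-modules. Assume the finiteness condition (Fg) of \cite{EHSST}: the ring $\HH^*(A)$ is noetherian, and $\Ext^*_A(A/\rad A,A/\rad A)$ is finitely generated over it. Write $\V_A$ for the set of homogeneous primes of $\HH^*(A)$ that do not contain $\HH^{>0}(A)$. Benson, Iyengar and Krause \cite{BIK08,BIK12} attach to each module $M$ subsets $\supp M$ and $\cosupp M$ of $\V_A$.

Call a finite dimensional bimodule $N$ \emph{central} if it is projective on each side and
\[
\zeta\otimes_AN-N\otimes_A\zeta\in\Ext^*_{A^e}(N,N)
\]
is nilpotent for each $\zeta\in\HH^*(A)$ of even degree. Call a thick subcategory of $\StMod A$ \emph{saturated} if it is closed under $N\otimes_A-$ for all central $N$.

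\begin{theorem}\label{i:main}
The maps that send a subset $\cU\subseteq\V_A$ to
\[
\{M\mid\supp M\subseteq\cU\}\qquad\text{and}\qquad\{M\mid\cosupp M\subseteq\cU\}
\]
are bijections onto the saturated localizing, respectively colocalizing, subcategories of $\StMod A$. Saturation can be tested with a single central bimodule.
\end{theorem}

\begin{corollary}\label{i:perp}
The map $\sS\mapsto\sS^\perp$ is a bijection from the saturated localizing subcategories of $\StMod A$ to the saturated colocalizing ones. Its inverse is $\sS\mapsto{}^\perp\sS$.
\end{corollary}

Classifications of this kind were obtained for finite groups in \cite{BIK11a,BIK12} and for finite group schemes in \cite{BIKP18,BIKP17}. They concern subcategories closed under tensor product with finite dimensional modules, and their proofs pass through elementary abelian subgroups or $\pi$-points. Theorem~\ref{i:main} needs neither subgroups nor a tensor product. It applies to all blocks of finite groups, to Hecke algebras of type $A$ in characteristic zero \cite{Li}, and to all finite tensor categories with finitely generated cohomology \cite{Be}.

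When there is a tensor product, one wants to know whether the saturated subcategories are just the tensor ideals. This turns out to be a question about objects of finite length. For a finite tensor category $\C$, write $\Stab\C$ for the stable category of its ind-completion.

\begin{theorem}\label{i:tensor}
Let $\C$ be a braided finite tensor category over an algebraically closed field, with finitely generated cohomology in the sense of \cite{EO}. The following conditions are equivalent.
\begin{enumerate}
\item If $X,Y\in\Stab(\C\boxtimes\C)$ have finite length and $\supp X\subseteq\supp Y$, then $X$ lies in the thick ideal generated by $Y$.
\item Over each algebraically closed extension field, this holds whenever $\supp Y$ is a single closed point.
\item Support classifies the localizing ideals of $\Stab(\C\boxtimes\C)$.
\item Cosupport classifies the Hom closed colocalizing subcategories of $\Stab(\C\boxtimes\C)$.
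\end{enumerate}
When they hold, the classifications in \textup{(3)} and \textup{(4)} also hold for $\Stab\C$.
\end{theorem}

The usual direction of argument is from localizing subcategories to thick ones, and Theorem~\ref{i:tensor} reverses it. Nakano, Vashaw and Yakimov \cite{NVY} conjecture that support classifies the thick ideals for every finite tensor category. Within the class of categories in Theorem~\ref{i:tensor}, their conjecture is thus equivalent to stratification, and also to costratification. Section~\ref{s:monoidal} has a version without a braiding. It shows as well that the classifications for a group $G$ in \cite{BIK11a,BIK12} follow from the earlier theorem of Benson, Carlson and Rickard \cite{BCR} for $G\times G$.

We do not prove that the conditions of Theorem~\ref{i:tensor} always hold. For a general Hopf algebra, the subcategories classified unconditionally are therefore the saturated ones. We do settle the question for a non-cocommutative analogue of $p$-groups. Say that a finite dimensional Hopf algebra $H$ in characteristic $p>0$ \emph{has a central series} if $H=k$, or if $H$ has a central Hopf subalgebra, isomorphic as an algebra to $k[z]/(z^p)$, such that $H/zH$ has a central series. Examples are group algebras of $p$-groups and all Hopf algebras that are both local and connected.

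\begin{theorem}\label{i:hopf}
If $H$ has a central series, then $H^*(H,k)$ is finitely generated. Support and cosupport put the subsets of $\Proj H^*(H,k)$ in bijection with all localizing, respectively all colocalizing, subcategories of $\StMod H$.
\end{theorem}

All of this comes from one construction. Let $\T$ be a dg category whose cohomology is finite over a polynomial ring $P$ of Hochschild classes. In Section~\ref{s:central} we build adjoint functors $q\colon\D(P)\to\T$ and $q_*\colon\T\to\D(P)$. When $\T$ is smooth, its identity functor is finitely built from $qq_*$, while $q_*q$ is finitely built from the identity functor of $\D(P)$. In Section~\ref{s:class} these two facts carry thick, localizing and colocalizing subcategories back and forth, even with coefficients in an arbitrary category. Sections~\ref{s:alg}, \ref{s:monoidal} and \ref{s:hopf} prove Theorems~\ref{i:main}, \ref{i:tensor} and \ref{i:hopf}.

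Several ideas are borrowed. Comparison with a polynomial ring of cohomology operators is used in \cite{BIK11a,CI}, and criteria for transferring stratification along a functor appear in \cite{Sh,BCHV,SW}. The thick subcategory generated by the diagonal is studied for commutative rings by Briggs, Iyengar, Letz and Pollitz \cite{BILP}. Actions of bimodules occur in \cite{BKSS}, and classification relative to an action in \cite{St}. Condition (2) above uses generic points as in \cite{BIKP18}; compare the reduction to periodic objects in \cite{BPW}. Negron and Pevtsova \cite{NP} classified thick ideals for several families of non-cocommutative Hopf algebras.

\section{Support, cosupport and linear functors}\label{s:prelim}

We work with presentable stable $k$-linear $\infty$-categories, or equivalently with their dg models \cite{Lu,To}. A \emph{continuous} functor is one that is $k$-linear and preserves colimits. The tensor product of such categories satisfies $\D(\mathcal A)\otimes\D(\mathcal B)\simeq\D(\mathcal A\otimes_k\mathcal B)$ for dg algebras $\mathcal A$ and $\mathcal B$. Triangulated notions refer to homotopy categories.

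\subsection*{Support and cosupport}
Let $R$ be a graded-commutative noetherian ring acting on a triangulated category $\U$ with a compact generator $C$. We write $r_X$ for the action of $r$ on $X$, and use the notation of \cite{BIK08,BIK12}. Thus $\Spec R$ is the set of homogeneous primes, $\gam_\V$ and $\gam_\fp$ are the local cohomology functors, $\lam^\fp$ is the right adjoint of $\gam_\fp$, and $\kos X\fa$ is a Koszul object. By definition,
\[
\supp X=\{\fp\mid\gam_\fp X\neq0\}\qquad\text{and}\qquad\cosupp X=\{\fp\mid\lam^\fp X\ne0\}.
\]
The following facts are standard; see \cite[\S\S5--6]{BIK08}, \cite[\S2]{BIK11b} and \cite[Lemma~2.2]{Ne}.
\begin{itemize}
\item[(F1)] An object lies in the thick subcategory generated by the cone of any of its nilpotent graded endomorphisms. The ideal $\fa$ acts nilpotently on $\kos X\fa$, and $\Thick(X)=\Thick(\kos X\fa)$ when $\fa$ acts nilpotently on $X$.
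\item[(F2)] One has $\gam_{\V(\fa)}\U=\Loc(\kos C\fa)$. The compact objects supported in $\V(\fa)$ are those on which $\fa$ acts nilpotently, and they form $\Thick(\kos C\fa)$.
\item[(F3)] A compact object in the localizing subcategory generated by some compact objects lies in the thick subcategory that they generate.
\item[(F4)] If $\Hom^*(C,X)$ is finitely generated with annihilator $\fa$, then $\supp X=\V(\fa)$.
\end{itemize}

\subsection*{Polynomial rings}
A \emph{polynomial ring} $P$ will always have finitely many variables, all of even degree, and zero differential. A dg $P$-module with finitely generated cohomology is compact, because $P$ is noetherian of finite global dimension. Our main input is the next result, which is \cite[Theorem~8.1]{BIK11b} together with \cite[Theorem~10.3 and Corollary~9.6]{BIK12}.

\begin{theorem}\label{t:poly}
The localizing subcategories of $\D(P)$ are the subcategories $\{X\mid\supp X\subseteq\cU\}$, and the colocalizing ones are the subcategories $\{X\mid\cosupp X\subseteq\cU\}$, for $\cU\subseteq\Spec P$. Moreover $\Hom^*(X,Y)=0$ if and only if $\supp X\cap\cosupp Y=\varnothing$.\qed
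\end{theorem}

Given a finitely generated graded-commutative $k$-algebra $R$, we choose a polynomial ring $P$ mapping onto its even part. Then $\Spec R$ and $\Spec(R\otimes R)$ embed in $\Spec P$ and $\Spec(P\otimes P)$: odd elements have square zero, except in characteristic two, where all squares come from $P$ or $P\otimes P$. Supports and cosupports are unchanged, by \cite[Corollary~7.8]{BIK12}. We use these identifications freely.

\subsection*{Functors that are linear on a generator}
The functors constructed below need not commute with the ring actions. It is enough that they do so on one object.

\begin{lemma}\label{l:linear}
Let $\U,\U'$ be $P$-linear categories with compact generators $C,C'$. Let $F\colon\U\to\U'$ be continuous, with $FC=C'$ and $F(x_C)=x_{C'}$ for all $x\in P$, and let $F_*$ be its right adjoint.
\begin{enumerate}
\item Both $F$ and $F_*$ commute with each $\gam_{\V(\fa)}$ and each $\gam_\fp$.
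\item One has $\supp F_*Y=\supp Y$ and $\cosupp F_*Y=\cosupp Y$ for all $Y\in\U'$.
\item One has $\Thick(F(\kos C\fa))=\Thick(\kos{C'}\fa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S\subseteq P$ be a multiplicative set of homogeneous elements, and $\V$ the set of primes meeting $S$. An object $X$ is $\V$-torsion when $\Hom^*(C,X)$ is $S$-torsion. These objects form $\Loc(\kos Cs\mid s\in S)$, so the objects right orthogonal to them, the \emph{local} ones, are those on which $S$ acts invertibly.

An element $x$ acts on $\Hom^*(C',FX)$ in two commuting ways, through $x_{FX}$ and through $F(x_X)$. The objects $X$ for which the difference is locally nilpotent form a localizing subcategory containing $C$, so this holds for all $X$. Hence $FX$ is local when $X$ is local, and $F(\kos Cs)$ is torsion for $s\in S$. Therefore $F$ preserves localization triangles, and $F\gam_\V\cong\gam_\V F$.

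The isomorphism $\Hom^*(C,F_*Y)\cong\Hom^*(C',Y)$ is $P$-linear. So $F_*$ also preserves torsion objects and local objects, and it is conservative. The functors in (1) are composites of functors $\gam_\V$ and the complementary localizations, for sets $\V$ as above. This proves (1).

Taking right adjoints in $F\gam_\fp\cong\gam_\fp F$ gives $\lam^\fp F_*\cong F_*\lam^\fp$, and (2) follows. For (3), put $\gam=\gam_{\V(\fa)}$. Then
\[
\Loc(F(\kos C\fa))=\Loc(F\gam C)=\Loc(\gam C')=\Loc(\kos{C'}\fa),
\]
and (F3) applies.
\end{proof}

\section{Central functors}\label{s:central}

Let $\T$ be a category with a compact generator $G$, and let $\Fun(\T)$ be its category of continuous endofunctors. By Morita theory, $\Fun(\T)$ is the derived category of bimodules over the dg endomorphism algebra of $G$. It has the compact generator
\[
B=G\otimes_k\RHom(G,-),\qquad\text{with}\quad\Hom^*(B,F)\cong\Hom^*_\T(G,FG).
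\]
We call the compact objects of $\Fun(\T)$ \emph{finite functors}. The category $\T$ is \emph{smooth} if $\Id_\T$ is finite. The graded endomorphism ring of $\Id_\T$ is the Hochschild cohomology $\HH^*(\T)$.

\emph{In this section and the next, $\T$ is smooth, and $P\to\HH^*(\T)$ is a homomorphism from a polynomial ring over which $\End^*_\T(G)$ is finitely generated.} Let $I\subseteq P$ be the annihilator of $\End^*_\T(G)$.

The ring $P\otimes P$ acts on $\Fun(\T)$: at an object $M$, the elements $x\otimes1$ and $1\otimes x$ act on $F$ by $x_{FM}$ and $F(x_M)$. On $B$ they act through $x_G$ on the first and the second occurrence of $G$, by Yoneda's lemma. Let $J$ be the kernel of the multiplication map $P\otimes P\to P$. Ideals of $P$ act on functors through the first factor.

A functor is \emph{central} if it is finite and $J$ acts nilpotently on it. By (F2), the central functors form $\Thick(\kos BJ)$. Smoothness says precisely that $\Id_\T$ is central.

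\begin{lemma}
There is a continuous functor $q\colon\D(P)\to\T$ with $q(P)=G$ and $q(x_P)=x_G$ for all $x\in P$.
\end{lemma}

\begin{proof}
Write $P=k[x_1,\dots,x_n]$. The associative dg algebra $k[x_i]$ is free, so $x_i$ defines a morphism from $k[x_i]$ to the dg endomorphism algebra of $\Id_\T$. This gives a continuous functor $\D(k[x_i])\to\Fun(\T)$ sending $k[x_i]$ to $\Id_\T$. Let $q$ be the composite
\[
\D(P)\simeq\bigotimes_i\D(k[x_i])\longrightarrow\Fun(\T)^{\otimes n}\longrightarrow\Fun(\T)\longrightarrow\T,
\]
where the last two arrows are composition of functors and evaluation at $G$.
\end{proof}

Fix any $q$ with these properties. Its right adjoint $q_*$ is continuous, since $q$ preserves compact objects. Set $E=qq_*$.

\begin{proposition}\label{p:key}
The following statements hold.
\begin{enumerate}
\item The central functors on $\T$ form $\Thick(E)$. In particular, $\Id_\T\in\Thick(E)$.
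\item In $\Fun(\D(P))$ one has $\Thick(q_*q)=\Thick(\kos{\Id}I)\subseteq\Thick(\Id)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $\Fun(\D(P))$ with $\D(P\otimes P)$. The identity functor corresponds to $P\simeq\kos{(P\otimes P)}J$.

(1) Consider the continuous functor
\[
\Psi\colon\Fun(\D(P))\longrightarrow\Fun(\T),\qquad F\longmapsto qFq_*.
\]
It sends the generator $P\otimes_k\RHom(P,-)$ to $G\otimes_k\RHom(P,q_*-)\simeq B$, and it is $P\otimes P$-linear on this generator. Since $\Psi(\Id)=E$, Lemma~\ref{l:linear}(3) gives $\Thick(E)=\Thick(\kos BJ)$.

(2) The dg module corresponding to $q_*q$ has cohomology $\End^*_\T(G)$, with both $x\otimes1$ and $1\otimes x$ acting as $x_G$. It is therefore compact, with support $\V(J)\cap\V(I)$. The same is true of $\kos{\Id}I$. Now apply Theorem~\ref{t:poly} to $P\otimes P$, and use (F3).
\end{proof}

\section{Saturated subcategories}\label{s:class}

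Let $\U$ be any presentable stable $k$-linear category. All the functors above extend to $\T\otimes\U$ and $\D(P)\otimes\U$ by acting on the first factor, and we keep their names. Proposition~\ref{p:key} gives the same relations among the extended functors. A thick subcategory of $\T\otimes\U$ is \emph{saturated} if it is closed under the central functors of $\T$; equivalently, if it is closed under $E$.

\begin{lemma}\label{l:products}
The functors $q$ and $q_*$ between $\D(P)\otimes\U$ and $\T\otimes\U$ preserve coproducts and products. Every saturated thick subcategory $\sS$ satisfies $\sS=q_*^{-1}(q^{-1}\sS)$.
\end{lemma}

\begin{proof}
Each object $M$ lies in $\Thick(EM)$. This gives the last assertion, and shows that $q_*$ is conservative. Both functors are continuous, and $q_*$ preserves products because it is a right adjoint. The functor $q_*q$ preserves products because it lies in $\Thick(\Id)$. Since $q_*$ is conservative, $q$ preserves them too.
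\end{proof}

\begin{theorem}\label{t:compare}
The map $\sS'\mapsto q_*^{-1}\sS'$ is a bijection from the thick subcategories of $\D(P)\otimes\U$ that are generated by objects on which $I$ acts nilpotently, to the saturated thick subcategories of $\T\otimes\U$. The same holds with ``localizing'' or ``colocalizing'' in place of ``thick''.
\end{theorem}

\begin{proof}
Write $\langle-\rangle$ for the relevant kind of closure. The subcategory $q_*^{-1}\sS'$ is of the same kind as $\sS'$. It is saturated, since $q_*EM=(q_*q)q_*M$ lies in $\Thick(q_*M)$.

Let $\sS$ be saturated. Then $q^{-1}\sS$ contains $\langle q_*\sS\rangle$, so Lemma~\ref{l:products} gives $\sS=q_*^{-1}\langle q_*\sS\rangle$. The ideal $I$ acts nilpotently on each $q_*M$, because $q_*M$ lies in $\Thick(q_*EM)=\Thick(\kos{(q_*M)}I)$. So the map is surjective.

Suppose that $I$ acts nilpotently on $X\in\sS'$. Then $\Thick(X)=\Thick(q_*qX)$ by (F1), so $qX$ lies in $q_*^{-1}\sS'$ and $X$ lies in $\langle q_*(q_*^{-1}\sS')\rangle$. Thus $\sS'=\langle q_*(q_*^{-1}\sS')\rangle$, and the map is injective.
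\end{proof}

For $\cU\subseteq\V(I)$, put
\[
\T_\cU=\{M\in\T\mid\supp M\subseteq\cU\}\qquad\text{and}\qquad\T^\cU=\{M\in\T\mid\cosupp M\subseteq\cU\}.
\]

\begin{theorem}\label{t:class}
The maps $\cU\mapsto\T_\cU$ and $\cU\mapsto\T^\cU$ are bijections from the subsets of $\V(I)$ to the saturated localizing, respectively colocalizing, subcategories of $\T$.
\end{theorem}

\begin{proof}
By (F4) one has $\supp G=\V(I)$. So $\gam_\fp$ and $\lam^\fp$ vanish for $\fp\notin\V(I)$, and all supports and cosupports lie in $\V(I)$. By Lemma~\ref{l:linear}, the functor $q_*$ preserves supports and cosupports. Thus $\T_\cU$ and $\T^\cU$ are the preimages under $q_*$ of the subcategories in Theorem~\ref{t:poly}, and they are saturated as in the previous proof.

Conversely, if $\sS$ is saturated and localizing or colocalizing, then so is $q^{-1}\sS$ localizing or colocalizing, and $\sS=q_*^{-1}(q^{-1}\sS)$ by Lemma~\ref{l:products}. Hence both maps are surjective. They are injective because, for $\fp\in\V(I)$, the object $(\kos G\fp)_\fp$ has support and cosupport $\{\fp\}$; see \cite[(3.1) and Theorem~4.13]{BIK12}.
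\end{proof}

\begin{corollary}\label{c:perp}
For $M,N\in\T$, one has $\Hom^*(FM,N)=0$ for all central $F$ if and only if $\supp M\cap\cosupp N=\varnothing$. If $\cU'$ is the complement of $\cU$ in $\V(I)$, then $(\T_\cU)^\perp=\T^{\cU'}$ and ${}^\perp(\T^{\cU'})=\T_\cU$.
\end{corollary}

\begin{proof}
For the first assertion it is enough to take $F=E$. Since $\Hom^*(EM,N)\cong\Hom^*(q_*M,q_*N)$, Theorem~\ref{t:poly} applies. The case $F=\Id$ now shows that there are no maps from $\T_\cU$ to $\T^{\cU'}$. The remaining inclusions follow from the adjunction between $\gam_\fp$ and $\lam^\fp$.
\end{proof}

\section{Finite dimensional algebras}\label{s:alg}

Let $A$ be a finite dimensional algebra with $A/\rad A$ separable, and write $\D^b(A)$ for the bounded derived category of finite dimensional modules. Let $\T=\T(A)$ be its ind-completion. This is the homotopy category of complexes of injective modules \cite{Kr}, and $G=A/\rad A$ is a compact generator.

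\subsection*{Bimodules}
Smoothness of $\T(A)$ is known \cite{ELS}. We need it in the following form.

\begin{lemma}\label{l:bimod}
There is a contravariant equivalence $\Phi$ from $\D^b(A^e)$ to the finite functors on $\T$. It sends $\Hom_k(V,W)$ to $V\otimes_k\RHom(W,-)$, and a bimodule $N$ that is projective on each side to $\Hom_A(N,-)$. In particular, $\T$ is smooth and $\HH^*(\T)=\HH^*(A)$.
\end{lemma}

\begin{proof}
A continuous endofunctor $F$ is the same as an exact functor $(X,Y)\mapsto\RHom(X,FY)$ from $\D^b(A)^{\mathrm{op}}\otimes\D^b(A)$ to $\D(k)$. The functor $\Hom_k(-,-)$ from this tensor product to $\D^b(A^e)$ is fully faithful, by the K\"unneth formula. By separability, each simple $A^e$-module is a summand of $\Hom_k(G,G)$. So $\Fun(\T)$ is the category of exact $k$-linear functors $\D^b(A^e)\to\D(k)$, and its compact objects are the representable functors. This defines $\Phi$, with
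\[
\RHom(X,\Phi(N)Y)\simeq\RHom_{A^e}(N,\Hom_k(X,Y)).
\]
The two formulas follow from the K\"unneth formula and from adjunction.
\end{proof}

Assume now that $A$ is self-injective and satisfies (Fg), and let $P$ map onto the even part of $\HH^*(A)$. If $\zeta_G=0$, then $\zeta$ acts as zero on $B$, hence nilpotently on the finite functor $\Id$. Thus $\V(I)=\Spec\HH^*(A)$.

The ring $P\otimes P$ acts on $\D^b(A^e)$ by the operators $\zeta\otimes_A-$ and $-\otimes_A\zeta$, and also through $\Phi$. Up to the order of the factors, the two actions agree on the generator $\Hom_k(G,G)$, so they differ by nilpotent operators on every object. Hence $\Phi(X)$ is central exactly when each $\zeta\otimes_AX-X\otimes_A\zeta$ is nilpotent. We then call the complex $X$ central.

\begin{proof}[Proof of Theorem~\ref{i:main} and Corollary~\ref{i:perp}]
Identify $\StMod A$ with the subcategory $A^\perp\subseteq\T$ of acyclic complexes \cite{Kr}. By (Fg), the ideal $P^{>0}$ acts nilpotently on $X\in\D^b(A)$ if and only if $\Ext^*_A(X,G)$ is finite dimensional, that is, if and only if $X$ is perfect. So $\Loc(A)=\gam_{\V(P^{>0})}\T$, and \cite[Corollary~4.9]{BIK12} yields
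\[
\StMod A=\T_{\V_A}=\T^{\V_A}.
\]
In view of Theorem~\ref{t:class} and Corollary~\ref{c:perp}, it remains to compare the two meanings of ``saturated''.

Let $X\in\D^b(A^e)$ be central. The $P\otimes P$-module
\[
\Ext^*_A(X,G)\cong\Ext^*_{A^e}(X,\Hom_k(A,G))
\]
is finitely generated. One copy of $P^{>0}$ acts on it through the projective module $A$, hence as zero. By centrality the other copy acts nilpotently. So this module is finite dimensional, and $X$ is perfect as a complex of left modules. By symmetry it is also perfect as a complex of right modules.

Truncating a minimal projective resolution of $X$ gives a triangle $X'\to X\to\Sigma^mN\to$, where $X'$ is perfect over $A^e$ and $N$ is a bimodule that is projective on each side. We claim that $X'$ is central. Operators of positive degree are nilpotent on any perfect complex. As for degree zero, the ring $\HH^0(A)\otimes\HH^0(A)$ is artinian, so the bimodules on which the operators of degree zero in $J$ are nilpotent form a direct factor of the module category. The minimal resolution lies in this factor. This proves the claim, and it follows that $N$ is central.

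The functor $\Phi(A^e)=\Hom_k(A,k)\otimes_k\RHom(A,-)$ vanishes on $\StMod A$, and hence so does $\Phi(X')$. Thus on $\StMod A$ every central functor, and $E$ in particular, is a shift of $\Hom_A(N,-)$ for a central bimodule $N$.

Finally, since $A$ is self-injective, the functors $\Hom_A(N,-)$ and $N\otimes_A-$ form the same class as $N$ ranges over the bimodules that are projective on each side. Passing to an adjoint functor exchanges the two actions of $P$, so it preserves centrality within this class. The central bimodules therefore give the same functors in either form.
\end{proof}

\section{Monoidal categories}\label{s:monoidal}

In this section $\T$ is smooth and monoidal, with a tensor product that is continuous in each variable. We assume that the unit $\one$ is compact and that compact objects have compact left and right duals. No braiding is assumed. Let $P\to\End^*(\one)$ be a homomorphism such that $x\otimes G=G\otimes x$ for all $x\in P$, and such that $\End^*(G)$ is finitely generated over $P$. The first condition is automatic when there is a braiding. The ring $P$ acts by $x_M=x\otimes M$. The category $\T\otimes\T$ satisfies the same hypotheses over $P\otimes P$, as does $\T_K=\T\otimes\D(K)$ over any extension field $K$.

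A \emph{tensoring functor} is a functor $X\otimes-\otimes Y$ with $X$ and $Y$ compact, and an \emph{ideal} is a thick subcategory closed under these functors. For colocalizing subcategories in the braided case this is the condition of being Hom closed; compare \cite[Lemma~8.5]{BIK12}. Say that $\T$ is \emph{stratified} if its localizing ideals are the $\T_\cU$, and \emph{costratified} if its colocalizing ideals are the $\T^\cU$.

Let $\sO\subseteq\Fun(\T)$ be the thick subcategory generated by the tensoring functors. It consists of central functors. Indeed, composition with a tensoring functor preserves finite functors, and $\Id$ is finite. Moreover $x\otimes X-X\otimes x$ vanishes for $X=G$, so it is nilpotent for all compact $X$.

\begin{theorem}\label{t:monoidal}
The following conditions are equivalent.
\begin{enumerate}
\item Every central functor on $\T$ lies in $\sO$.
\item For all $m\ge1$, the category $\T^{\otimes m}$ is stratified and costratified.
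\item The category $\T\otimes\T$ is stratified.
\item The category $\T\otimes\T$ is costratified.
\item If $X,Y\in\T\otimes\T$ are compact and $\supp X\subseteq\supp Y$, then $X$ lies in the ideal generated by $Y$.
\item For each algebraically closed field $K\supseteq k$, condition \textup{(5)} holds for $\T_K$ whenever $\supp Y=\V(\fq)$ for a prime $\fq$ with $\dim(P\otimes P)_K/\fq\le1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (1) says that $E\in\sO$. It passes to tensor products and to extension fields, since there one may take $E\otimes E$ and $E_K$ in the role of $E$. It also implies that the ideals are the saturated subcategories. So (1) implies (2), by Theorem~\ref{t:class}, and (2) contains (3) and (4).

(3) or (4) $\Rightarrow$ (5): Let $\sS$ be the localizing ideal generated by $Y$; it is generated by compact objects. Under (3) it is defined by a condition on supports. Under (4) the colocalizing ideal $\sS^\perp$ is defined by a condition on cosupports, so $\sS={}^\perp(\sS^\perp)$ is defined by a condition on supports, by Corollary~\ref{c:perp}. In either case $X\in\sS$, and (F3) applies.

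(5) $\Rightarrow$ (1): Duality on compact objects gives an equivalence
\[
\kappa\colon\T\otimes\T\longrightarrow\Fun(\T),\qquad X\boxtimes Y\longmapsto X\otimes_k\RHom(\one,Y\otimes-).
\]
It is $P\otimes P$-linear on $G\boxtimes G$, so it preserves supports by Lemma~\ref{l:linear}. For compact $Y$ there is a double dual $Y^\dagger$ with $\RHom(\one,Y\otimes-)\simeq\RHom(\one,-\otimes Y^\dagger)$. It follows that, for compact $X,X',Y,Y'$ and any $W$,
\[
\kappa\bigl((X\boxtimes Y)\otimes W\otimes(X'\boxtimes Y')\bigr)\simeq(X\otimes-\otimes X')\circ\kappa(W)\circ(Y'\otimes-\otimes Y^\dagger).
\]
Hence $\kappa^{-1}\sO$ is an ideal, and it contains $\kappa^{-1}(\Id)$. By (F4) one has $\supp\Id=\V(J)\cap\V(I)$, and this set contains the support of every central functor. So (5) gives $E\in\sO$.

Applying (1) $\Rightarrow$ (5) over $K$ shows that (1) implies (6).

(6) $\Rightarrow$ (1): Consider the continuous functor
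\begin{equation}\label{e:theta}
\Theta\colon\D(P)\longrightarrow\Fun(\T),\qquad W\longmapsto q\circ(W\otimes_P-)\circ q_*.
\end{equation}
Since $\Theta(P)=E$, it suffices by (F3) to show that $\Theta^{-1}\Loc(\sO)=\D(P)$. By Theorem~\ref{t:poly}, we need for each $\fp\in\Spec P$ an object $W$ with $\fp\in\supp W$ and $\Theta(W)\in\Loc(\sO)$. If $\fp\notin\V(I)$, take $W=\gam_\fp P$; then $\Theta(W)=0$.

Suppose $\fp\in\V(I)$. Let $K$ be an algebraic closure of the field of fractions of $P/\fp$. Let $\fm$ be the ideal generated by the homogeneous elements in the kernel of the resulting map $P_K\to K$. It is prime, $\fm\cap P=\fp$, and $\dim P_K/\fm\le1$. Set $W=\kos{P_K}\fm$, and let $\fq$ be the preimage of $\fm$ under multiplication.

The finite functor $\Theta_K(W)=\Psi_K(\kos{\Id}\fm)$ is supported in $\V(\fq)$, by Lemma~\ref{l:linear}. The functor $\kos{\Id_{\T_K}}\fm$ has support exactly $\V(\fq)$. By (6) and the description of $\kappa$, the functor $\Theta_K(W)$ lies in the thick subcategory generated by the tensoring functors of $\T_K$, which is generated by $(G\otimes-\otimes G)_K$. Restricting scalars to $k$ gives $\Theta(W)\in\Loc(\sO)$. Finally, $H^*W$ is annihilated by $\fp$ and $(H^*W)_\fp\neq0$, so $\fp\in\supp W$.
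\end{proof}

\begin{proof}[Proof of Theorem~\ref{i:tensor}]
Let $\T$ be the ind-completion of $\D^b(\C)$. It is smooth by Lemma~\ref{l:bimod}, and the K\"unneth formula identifies $\T\otimes\T$ with the ind-completion of $\D^b(\C\boxtimes\C)$. As in Section~\ref{s:alg}, the stable category consists of the objects whose support, or equivalently cosupport, avoids the maximal ideal.

In the bounded derived category of a finite tensor category, every non-zero ideal contains the perfect complexes. Indeed, tensoring a non-zero complex with a projective generator gives a non-zero sum of shifts of projectives, and any non-zero projective generates all the others as an ideal. So conditions (1) and (2) of Theorem~\ref{i:tensor} are conditions (5) and (6) of Theorem~\ref{t:monoidal}. They therefore imply (3), (4) and the final assertion. Conversely, the argument for ``(3) or (4) $\Rightarrow$ (5)'' applies unchanged in the stable category.
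\end{proof}

\begin{remark}
For the group algebra of a finite group over any field, condition (6) of Theorem~\ref{t:monoidal} holds by \cite{BCR}. This recovers the classifications of \cite{BIK11a,BIK12}, and Theorem~\ref{t:compare} gives more. It describes the localizing and colocalizing ideals with coefficients in $\U=\D(S)$, for any $k$-algebra $S$. It also describes the ideals that are closed under neither coproducts nor products: for arbitrary modules $M$ and $N$, the module $N$ is finitely built from the tensor products of $M$ with simple modules if and only if $q_*N\in\Thick(q_*M)$.
\end{remark}

\section{Hopf algebras with a central series}\label{s:hopf}

In this section $k$ has characteristic $p>0$, Hopf algebras are finite dimensional, and $H^*(H)$ stands for $\Ext^*_H(k,k)$. A Hopf algebra is free over each Hopf subalgebra, by the Nichols--Zoeller theorem. Hopf algebras with a central series are local, and they form a class closed under tensor products and field extensions.

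\begin{lemma}
A Hopf algebra $H$ that is local and connected has a central series.
\end{lemma}

\begin{proof}
If $H\ne k$, choose a non-zero primitive element $z$ in the highest possible power of $\rad H$. By induction along the coradical filtration, each commutator $[z,y]$ is primitive. It lies in a higher power of $\rad H$, so it vanishes. Similarly $z^p=0$. The quotient $H/zH$ is again local and connected.
\end{proof}

\subsection*{Finite generation}
The next argument is a form of the classical transgression argument for central extensions; compare \cite{Wi}.

\begin{lemma}\label{l:fg}
If $H$ has a central series, then $H^*(H)$ is finitely generated.
\end{lemma}

\begin{proof}
Let $Z=k[z]/(z^p)$ be as in the definition, and put $\bar H=H/zH$. By induction $H^*(\bar H)$ is noetherian. Let $\pi_*=\RHom_H(\bar H,-)$ be the right adjoint of inflation.

Let $X$ be the Tate resolution of $k$ over $Z$. The dg algebra $D=k\otimes_ZX$ has zero differential. It is the tensor product of an exterior algebra on one generator and a divided power algebra with basis $\gamma_i$ in homological degree $2i$. The dg algebra $H\otimes_ZX$ is quasi-isomorphic to $\bar H$ and maps onto $D$, and $\pi_*k$ is the dual $D^\vee$, viewed as a module through this map.

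Each $\gamma_{p^j}$ is indecomposable in $D$. So the dual basis elements $e_0,\dots,e_r$ of $\gamma_{p^0},\dots,\gamma_{p^r}$, together with the socle $k$, span a submodule $M_r\subseteq D^\vee$ for which $M_r/k$ is a sum of shifts of $k$. Over $\bar H$, the connecting homomorphism sends $e_j$ to a class $\tau_j\in H^{2p^j+1}(\bar H)$. As $H^*(\bar H)$ is noetherian, there is a relation $\tau_r=\sum_{j<r}\tau_ja_j$ with the $a_j$ of positive degree. Then $e_r-\sum e_ja_j$ lifts to $\Ext^*_{\bar H}(k,M_r)$. The image $y$ of this lift in $\Ext^*_{\bar H}(k,\pi_*k)=H^*(H)$ restricts to the non-zero class $e_r\in H^{2p^r}(Z)$.

It follows that $\pi_*(\kos ky)$ has finite dimensional cohomology. Hence $\Ext^*_H(k,\kos ky)$ and its submodule $H^*(H)/(y)$ are finitely generated over $H^*(\bar H)$. So $H^*(H)$ is a finitely generated module over $H^*(\bar H)[y]$.
\end{proof}

\subsection*{The diagonal}
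Let $H$ be a local Hopf algebra with finitely generated cohomology. Since $k$ generates $\D^b(H)$, every thick subcategory is an ideal, and every non-zero one contains $H$. The same applies to the local Hopf algebra $H^e$. By Lemma~\ref{l:bimod}, condition (1) of Theorem~\ref{t:monoidal} for $\T(H)$ reads:
\begin{equation}
\Thick(H)=\Thick(\kos kJ)\quad\text{in }\D^b(H^e).\tag{$\Delta$}
\end{equation}
This condition passes to tensor products.

The algebra $Z=k[z]/(z^p)$ satisfies $(\Delta)$. Indeed, the complex of bimodules $Z\xrightarrow{z}Z$ has cohomology $k$ in two adjacent degrees, so it is a shift of $\kos kc$ for some $c\in H^2(Z^e)$. By (F1) and (F2), the subcategory $\Thick(Z)$ contains every complex supported in $\supp Z$. Consequently, support classifies the thick subcategories of $\D^b(Z^{\otimes n})$ for all $n$.

\begin{proposition}\label{p:step}
Let $k$ be algebraically closed, and let $L$ be a local Hopf algebra with a central Hopf subalgebra $Z'\cong k[z_1,\dots,z_r]/(z_i^p)$. Suppose that $L$ and $\bar L=L/(z_1,\dots,z_r)$ have finitely generated cohomology, and that $\bar L$ satisfies $(\Delta)$. If $X,Y\in\D^b(L)$ and $\supp X\subseteq\supp Y=\V(\fm)$ for a closed point $\fm$ of $\Proj H^*(L)$, then $X\in\Thick(Y)$.
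\end{proposition}

\begin{proof}
Let $Z_0=k[z_0]/(z_0^p)$, with $z_0$ primitive, and let $x_0$ generate $H^2(Z_0)$. Put $\Lambda=L\otimes Z_0$ and $\bar\Lambda=\bar L\otimes Z_0$. For $\xi\in k^r$, let $\sigma_\xi$ be the algebra automorphism of $\Lambda$ that fixes $L$ and sends $z_0$ to $z_0+\sum\xi_iz_i$. Then $\sigma_\xi\sigma_\eta=\sigma_{\xi+\eta}$. Write $\Lambda_\xi$ for the bimodule $\Lambda$ with right action twisted by $\sigma_\xi$.

Choose a closed point $\fn$ of $\Proj H^*(\Lambda)$ that lies over $\fm$ and does not contain $x_0$. Let $\fq$ be the corresponding point on the diagonal in $\Proj H^*(\Lambda^e)$.

\smallskip\noindent\emph{Step 1. There is a finite subgroup $\Xi\subseteq k^r$ such that $\kos k\fq\in\Thick(\Lambda_\xi\mid\xi\in\Xi)$ in $\D^b(\Lambda^e)$.}

Let $Q=Z'\otimes k[z_0,z_0']/(z_0^p,z_0'^p)$. There is an exact functor $W\mapsto L\otimes_{Z'}W$ from $Q$-modules to $\Lambda$-bimodules, where $z_0$ gives the left action of $Z_0$ and $z_0'$ the right action. It sends the modules
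\[
W=Q/(z_1,\dots,z_r,z_0'-z_0)\qquad\text{and}\qquad W_\xi=Q/\bigl(z_0'-z_0-\textstyle\sum\xi_iz_i\bigr)
\]
to $\bar\Lambda$ and $\Lambda_\xi$.

Let $a_1,\dots,a_r,b,b'\in H^2(Q)$ be the polynomial generators belonging to $z_1,\dots,z_r,z_0,z_0'$. The quotient of $Q$ by a space of linear forms is supported on the Frobenius twist of that space \cite{AS}. So $\supp W$ is the hyperplane $b+b'=0$, and each line in this hyperplane on which $b\ne0$ is the support of some $W_\xi$.

Consider the exact functor
\[
F\colon\D^b(Q)\longrightarrow\stmod\Lambda^e,\qquad M\longmapsto(L\otimes_{Z'}M)\otimes_k\kos k\fq.
\]
On $FW$, the map $F(b_W)$ is the action of the left hand copy of $x_0$. It is invertible, since this class is not in $\fq$. The maps $F(a_i)F(b)^{-1}$ lie in the finite dimensional algebra $\underline{\End}(FW)$, so a monic polynomial annihilates them all. Let $g_i\in k[a_i,b]$ be its homogenization; then $F(g_i)$ vanishes on $FW$.

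Put $W'=\kos W{(g_1,\dots,g_r)}$. After applying $F$, each of the $r$ cones defining $W'$ is the cone of a nilpotent map. So $FW\in\Thick(FW')$ by (F1). The support of $W'$ is a finite union of lines in $\supp W$ with $b\neq0$, so $W'$ lies in the thick subcategory generated by finitely many $W_\xi$. These $\xi$ generate a finite group $\Xi$, as the characteristic is positive. Thus $FW$ lies in $\Thick(\Lambda_\xi\mid\xi\in\Xi)$.

Now $\bar\Lambda$ satisfies $(\Delta)$, and $\fq$ contains the inflation of the ideal $J$ for $\bar\Lambda$. So $\kos k\fq\in\Thick(\bar\Lambda)$ in $\D^b(\Lambda^e)$. Tensoring with $\kos k\fq$ and using (F1) gives $\kos k\fq\in\Thick(FW)$. This proves the claim in the stable category, and hence in $\D^b(\Lambda^e)$, since $\Lambda^e\in\Thick(\Lambda)$.

\smallskip\noindent\emph{Step 2. If $M\in\D^b(\Lambda)$ has support $\V(\fn)$, then $\kos k\fn\in\Thick(\sigma_\xi^*M\mid\xi\in\Xi)$.}

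Choose $P$ and $q$ for $\T(L)$, and $q_0\colon\D(k[x_0])\to\T(Z_0)$. For $\T(\Lambda)$ use $P'=P[x_0]$ and $q'=q\otimes q_0$. The finite functor $\Theta(\kos{P'}\fn)$ of \eqref{e:theta} is supported in $\V(\fq)$. By (F2), Lemma~\ref{l:bimod} and Step~1, it lies in the thick subcategory generated by the functors $\sigma_\xi^*$ with $\xi\in\Xi$. Its value at $M$ is $q'(\kos{(q'_*M)}\fn)$. The dg module $\kos{(q'_*M)}\fn$ is compact with support $\V(\fn)$, so it generates $\Thick(\kos{P'}\fn)$. Lemma~\ref{l:linear}(3) completes this step.

\smallskip\noindent\emph{Step 3. The subcategory $\mathsf K=\Thick(\kos k\fn)$ of $\stmod\Lambda$ has no proper non-zero thick subcategory.}

The group $\Xi$ acts on $H^*(\Lambda)$, compatibly with supports. Let $\Xi_0$ be the stabilizer of $\fn$. Tensoring with $\kos k\fn$ annihilates the objects of $\stmod\Lambda$ supported at other closed points. So Step~2 shows that the $\Xi_0$-translates of any non-zero object of $\mathsf K$ generate $\mathsf K$.

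Given a non-zero thick subcategory of $\mathsf K$, let $\mathsf J$ be minimal among the finitely many non-zero intersections of its $\Xi_0$-translates. The translates of $\mathsf J$ generate $\mathsf K$, and distinct translates intersect in zero. If $M$ and $M'$ lie in distinct translates, then $M\otimes N\otimes M'=0$ for all $N$, since both translates are ideals. A dual $M^\vee$ is a summand of $M^\vee\otimes M\otimes M^\vee$. Hence $M^\vee\otimes M'=0$, and there are no maps from $M$ to $M'$.

It follows that $\gam_\fn\T(\Lambda)=\Loc(\mathsf K)$ is the direct product of the localizing subcategories generated by the distinct translates of $\mathsf J$. Let $I(\fn)$ be the injective hull of $H^*(\Lambda)/\fn$. Let $T$ be the object representing $\Hom_{H^*(\Lambda)}(\Hom^*(k,-),I(\fn))$, as in \cite[\S5]{BIK12}. Then $\Hom^*(k,T)=I(\fn)$, so $T$ lies in $\gam_\fn\T(\Lambda)$ and has the local endomorphism ring $\End(I(\fn))$. It therefore lies in one factor. But every non-zero object of $\gam_\fn\T(\Lambda)$ has a non-zero map to a shift of $T$. So there is only one factor, and $\mathsf J=\mathsf K$.

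\smallskip\noindent\emph{Step 4. Return to $L$.}

The complex $\kos{(Y\boxtimes k)}\fn$ has support $\V(\fn)$. By Step~3, the subcategory $\Thick(Y\boxtimes k)$ of $\D^b(\Lambda)$ contains $\kos k\fn$, and hence $q'(\kos{P'}\fn)$. Apply the continuous functor
\[
\Id\otimes\RHom_{Z_0}(k,-)\colon\T(L)\otimes\T(Z_0)\longrightarrow\T(L).
\]
It sends $Y\boxtimes k$ into $\Loc(Y)$. Since $H^*(Z_0)$ is free of rank two over $k[x_0]$, the functor $\RHom_{Z_0}(k,q_0-)$ is a sum of two shifts of the forgetful functor. Therefore $q(\kos{P'}\fn)\in\Loc(Y)$, where $\kos{P'}\fn$ is now viewed as a dg $P$-module.

The support of this dg module contains $\fm$. By Theorem~\ref{t:poly}, the object $q(\gam_\fm P)=\gam_\fm k$ lies in $\Loc(Y)$. So does $L$. As $\supp X\subseteq\V(\fm)$, the complex $X$ is an extension of $\gam_\fm X\in\Loc(\gam_\fm k)$ by an object of $\Loc(L)$. Hence $X\in\Loc(Y)$, and (F3) finishes the proof.
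\end{proof}

\begin{proof}[Proof of Theorem~\ref{i:hopf}]
Finite generation is Lemma~\ref{l:fg}. We prove $(\Delta)$ by induction on $\dim H$, over all fields at once; it is trivial for $H=k$. Let $\bar H=H/zH$ be the first quotient in a central series, and let $K\supseteq k$ be algebraically closed. By induction $\bar H_K\otimes\bar H_K$ satisfies $(\Delta)$, so Proposition~\ref{p:step} applies to $L=H_K\otimes H_K$. This verifies condition (6) of Theorem~\ref{t:monoidal} for primes of dimension one. For the maximal ideal it holds because every non-zero thick subcategory contains $L$.

Hence $H$ satisfies $(\Delta)$, and $\T(H)$ is stratified and costratified. All thick subcategories of $\T(H)$ are ideals, since $k$ generates its compact objects. Restricting to $\StMod H$ gives the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} G.~S. Avrunin and L.~L. Scott, \emph{Quillen stratification for modules}, Invent. Math. \textbf{66} (1982).

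\bibitem{BCHV} T.~Barthel, N.~Castellana, D.~Heard and G.~Valenzuela, \emph{Stratification and duality for homotopical groups}, Adv. Math. \textbf{354} (2019).

\bibitem{BCR} D.~J. Benson, J.~F. Carlson and J.~Rickard, \emph{Thick subcategories of the stable module category}, Fund. Math. \textbf{153} (1997).

\bibitem{BIK08} D.~J. Benson, S.~B. Iyengar and H.~Krause, \emph{Local cohomology and support for triangulated categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{41} (2008).

\bibitem{BIK11a} \bysame, \emph{Stratifying modular representations of finite groups}, Ann. of Math. \textbf{174} (2011).

\bibitem{BIK11b} \bysame, \emph{Stratifying triangulated categories}, J. Topol. \textbf{4} (2011).

\bibitem{BIK12} \bysame, \emph{Colocalizing subcategories and cosupport}, J. Reine Angew. Math. \textbf{673} (2012).

\bibitem{BIKP17} D.~J. Benson, S.~B. Iyengar, H.~Krause and J.~Pevtsova, \emph{Colocalising subcategories of modules over finite group schemes}, Ann. K-Theory \textbf{2} (2017).

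\bibitem{BIKP18} \bysame, \emph{Stratification for module categories of finite group schemes}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{Be} P.~A. Bergh, \emph{On the cohomology of finite tensor categories}, arXiv:2604.20491.

\bibitem{BPW} P.~A. Bergh, J.~Y. Plavnik and S.~Witherspoon, \emph{Support varieties for finite tensor categories: the tensor product property}, Ann. Represent. Theory \textbf{1} (2024).

\bibitem{BILP} B.~Briggs, S.~B. Iyengar, J.~C. Letz and J.~Pollitz, \emph{Locally complete intersection maps and the proxy small property}, arXiv:2007.08562.

\bibitem{BKSS} A.~B. Buan, H.~Krause, N.~Snashall and \O.~Solberg, \emph{Support varieties: an axiomatic approach}, Math. Z. \textbf{295} (2020).

\bibitem{CI} J.~F. Carlson and S.~B. Iyengar, \emph{Thick subcategories of the bounded derived category of a finite group}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem{ELS} A.~Elagin, V.~A. Lunts and O.~M. Schn\"urer, \emph{Smoothness of derived categories of algebras}, Mosc. Math. J. \textbf{20} (2020).

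\bibitem{EHSST} K.~Erdmann, M.~Holloway, N.~Snashall, \O.~Solberg and R.~Taillefer, \emph{Support varieties for selfinjective algebras}, K-Theory \textbf{33} (2004).

\bibitem{EO} P.~Etingof and V.~Ostrik, \emph{Finite tensor categories}, Mosc. Math. J. \textbf{4} (2004).

\bibitem{Kr} H.~Krause, \emph{The stable derived category of a noetherian scheme}, Compos. Math. \textbf{141} (2005).

\bibitem{Li} M.~Linckelmann, \emph{Finite generation of Hochschild cohomology of Hecke algebras of finite classical type in characteristic zero}, Bull. Lond. Math. Soc. \textbf{43} (2011).

\bibitem{Lu} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{NVY} D.~K. Nakano, K.~B. Vashaw and M.~T. Yakimov, \emph{On the spectrum and support theory of a finite tensor category}, Math. Ann. \textbf{390} (2024).

\bibitem{Ne} A.~Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{25} (1992).

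\bibitem{NP} C.~Negron and J.~Pevtsova, \emph{Hypersurface support and prime ideal spectra for stable categories}, Ann. K-Theory \textbf{8} (2023).

\bibitem{Sh} S.~Shamir, \emph{Stratifying derived categories of cochains on certain spaces}, arXiv:1102.2879.

\bibitem{SW} L.~Shaul and J.~Williamson, \emph{Lifting (co)stratifications between tensor triangulated categories}, arXiv:2012.05190.

\bibitem{St} G.~Stevenson, \emph{Support theory via actions of tensor triangulated categories}, J. Reine Angew. Math. \textbf{681} (2013).

\bibitem{To} B.~To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory}, Invent. Math. \textbf{167} (2007).

\bibitem{Wi} C.~Wilkerson, \emph{The cohomology algebras of finite dimensional Hopf algebras}, Trans. Amer. Math. Soc. \textbf{264} (1981).

\end{thebibliography}

\end{document}
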